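# Strong RSW bounds without integrability, via a Simon–Lieb inequality for $1\le q\le 2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Duminil-Copin, Hongler and Nolin bounded rectangle crossing probabilities for the critical FK-Ising model on $\mathbb Z^2$, uniformly in the boundary conditions. We prove such bounds in all topological rectangles, for every cluster weight $q\in[1,2]$, on every periodic planar lattice with the symmetries of the square. In particular the phase transition is continuous on all these lattices. We also show that on any planar graph of bounded geometry, with no symmetry assumption, bulk crossing bounds imply crossing bounds up to an arbitrarily rough free boundary. The main tool is a backbone expansion of the random-cluster model, which also proves the Simon–Lieb inequality for all $q\in[1,2]$.

## 1. Introduction

### 1.1 Definitions

Let $H$ be a finite multigraph with edge parameters $p_e\in[0,1)$, and let $q\ge1$. A *wiring* $\xi$ is a partition of the vertices, and $H/\xi$ is the quotient graph. The random-cluster measure on sets $\omega$ of open edges is
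$$\phi_H^\xi(\omega)\ \propto\ q^{k_\xi(\omega)}\prod_{e\in\omega}\frac{p_e}{1-p_e},$$
where $k_\xi(\omega)$ is the number of components of $\omega$ in $H/\xi$. The free measure $\phi^0_H$ corresponds to the partition into singletons. The symbol $\leftrightarrow$ denotes connection in $H/\xi$. An *open path* is a path of $H$ itself and does not use the wiring.

Let $\mathbb G$ be an infinite, connected, locally finite plane graph with polygonal edges. A *quad* is a simple cycle $\Gamma$ of $\mathbb G$ with four distinct vertices $a,b,c,d$ in cyclic order. Let $\Omega$ be the interior of $\Gamma$, and let $D$ be the graph of edges in $\overline\Omega$. Write $\ell$ for the extremal distance between $(ab)$ and $(cd)$ in $\Omega$, and $\mathcal C$ for the event that an open path in $D$ joins these arcs.

The **strong RSW property** says that for every $L>0$ there is $\eta>0$ such that, for every quad and every wiring $\xi$ of the vertices of $\Gamma$,
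$$\ell\le L\ \Longrightarrow\ \phi^\xi_D(\mathcal C)\ge\eta,\qquad\qquad \ell\ge 1/L\ \Longrightarrow\ \phi^\xi_D(\mathcal C)\le1-\eta. \tag{S}$$
By *bulk* crossing bounds we mean the weaker estimates in which the boundary conditions are imposed at a macroscopic distance from the crossing.

### 1.2 Previous results

The main theorem of Duminil-Copin, Hongler and Nolin [DHN] is (S) for straight rectangles in the critical model on $\mathbb Z^2$ with $q=2$. It has been extended as follows.

- **Square lattice.** Chelkak, Duminil-Copin and Hongler [CDH] proved (S) in all quads for $q=2$. Duminil-Copin, Sidoravicius and Tassion [DST] proved bulk bounds for $1\le q\le4$. Duminil-Copin, Manolescu and Tassion [DMT] proved (S) for $1\le q<4$.
- **Isoradial graphs.** Duminil-Copin, Li and Manolescu [DLM] proved bulk bounds for $1\le q\le 4$ on doubly periodic isoradial graphs.
- **The case $q=2$ on s-embeddings.** Chelkak [Che] and Mahfouf [Mah] proved bulk bounds. Chelkak and Wei [CW] recently proved (S) for s-embeddings whose edge lengths are comparable and whose angles are bounded below. These include the critical doubly periodic Ising models.
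- **General symmetric lattices.** Duminil-Copin and Tassion [DT] proved that at $p_c$ either bulk bounds hold or the transition is discontinuous. Their theorem does not decide which case occurs.

The results in the first three items use an exactly solvable structure: a fermionic or parafermionic observable, or the star–triangle relation. No such structure is known on a general lattice when $1<q<2$. To my knowledge, even the continuity of the transition was open in that setting.

### 1.3 New results

Following [DT], a *symmetric lattice* is a graph $\mathbb G$ as above that has $0$ as a vertex and is invariant under translations by $\mathbb Z^2$, rotation by $\pi/2$, and reflections in the axes.

**Theorem 1.** *Let $\mathbb G$ be a symmetric lattice, let $q\in[1,2]$, and let $p_e=p_c(\mathbb G,q)$ for all $e$. Then the wired infinite-volume measure has no infinite cluster, and (S) holds.*

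The case $\mathbb G=\mathbb Z^2$, $q=2$ contains the theorem of [DHN]. The new range is $1<q<2$. One example is the Union Jack lattice, whose homogeneous model is not isoradial.

The second theorem needs neither symmetry nor periodicity. Draw the dual $\mathbb G^*$ with polygonal edges, so that each $e^*$ meets $\mathbb G$ in one point, where it crosses $e$. Its parameters satisfy $p_ep_e^*=q(1-p_e)(1-p_e^*)$. The weighted graph has *bounded geometry* with constant $K$ if:

- all faces of $\mathbb G$ and $\mathbb G^*$, and hence all edges, have diameter at most $1$;
- each unit disc meets at most $K$ edges of either graph;
- all $p_e$ and $p_e^*$ lie in $[1/K,1-1/K]$.

Let $B(z,r)$ be the open disc, and let $A(z,r)=\{y:r<|y-z|<2r\}$. For $U\subset\mathbb R^2$, the graph $\mathbb G[U]$ consists of the vertices and edges contained in $U$. Let $O(z,r)$ be the event that an open circuit in $A(z,r)$ surrounds $z$. The bulk hypothesis, with constants $c_0,r_0>0$ and $N\in(0,\infty]$, is
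$$\phi^0_{\mathbb G[A(z,r)]}\big(O(z,r)\big)\ge c_0\quad\text{and}\quad \phi^0_{\mathbb G^*[A(z,r)]}\big(O(z,r)\big)\ge c_0\qquad\text{for all } z\in\mathbb R^2,\ r_0\le r\le N. \tag{W}$$

**Theorem 2.** *Let $q\in[1,2]$, and let $\mathbb G$ be a weighted plane graph of bounded geometry satisfying (W). Then (S) holds for all quads of diameter at most $N$, with $\eta$ depending only on $L,q,K,c_0,r_0$.*

This is new also for $q=2$. Combined with the circuit estimate of [Mah], it recovers the strong RSW theorem of [CW]. It extends that theorem to all s-embeddings covered by [Mah] that have bounded geometry in the sense above, which imposes no lower bound on angles or edge lengths. Since $N$ may be finite, Theorem 2 also applies on $\mathbb Z^2$ below the correlation length, where (W) follows from the near-critical crossing estimates of [DM].

The method rests on the following inequality, which does not use planarity.

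**Theorem 3 (Simon–Lieb inequality).** *Let $q\in[1,2]$. Let $H_1$ be a subgraph of a finite multigraph $H$. Let $S\subset V(H_1)$ contain every vertex of $H_1$ that is incident with an edge of $H$ outside $H_1$. If $x\in V(H_1)$ and $y\notin V(H_1)\setminus S$, then*
$$\phi^0_H(x\leftrightarrow y)\le\sum_{s\in S}\phi^0_{H_1}(x\leftrightarrow s)\,\phi^0_H(s\leftrightarrow y). \tag{1}$$
*Moreover, if $S$ is any vertex set and $\phi_H^S$ is the measure with $S$ wired, then*
$$\phi_H^S(x\leftrightarrow S)\le\sum_{s\in S}\phi^0_H(x\leftrightarrow s). \tag{2}$$

The cases $q=1$ and $q=2$ go back to Hammersley [Ham] and to Simon and Lieb [Sim, Lie]; see also [Gri, §9.4]. I know of no earlier proof for $1<q<2$.

The restriction $q\le2$ in Theorem 3 is necessary. Take the path $s_1xs_2$ with $S=\{s_1,s_2\}$, and put $t=p/(p+q(1-p))$. Then (2) reads
$$\frac{2t+(q-2)t^2}{1+(q-1)t^2}\le2t,$$
which fails for $q>2$ and small $t$. Accordingly, this paper proves nothing for $2<q<4$, a range that [DMT] covers on $\mathbb Z^2$.

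**Sources of ideas.** The backbone exploration is modelled on the one for Ising currents [Aiz]. Uniform even subgraphs of FK-Ising configurations appear in [GJ], and with sources in [ADTW]. Our observation is that the resulting weights remain monotone for all $q\in[1,2]$, because $q^n=2^n(q/2)^n$ and $q/2\le1$. In the plane, this monotonicity improves by a constant factor at each scale (Lemma 8), and that improvement replaces the observable. The induction over scales in §4.4 follows the strategy of [DMT].

**Standard facts.** We use the following properties for $q\ge 1$ [Gri]: the FKG inequality, the domain Markov property, finite energy and planar duality. The measure increases stochastically when edges are added or the wiring is coarsened. Merging two blocks of a wiring changes any probability by a factor of at most $q$.

## 2. Backbones and the proof of Theorem 3

From now on, $1\le q\le2$. Let
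$$n_\xi(\omega)=|\omega|-|V(H/\xi)|+k_\xi(\omega)$$
be the cycle rank of $\omega$ in $H/\xi$. Let $\pi$ be the product measure with parameters $p_e/(p_e+q(1-p_e))$. Then
$$\phi^\xi_H(\omega)=\frac{\pi(\omega)\,q^{n_\xi(\omega)}}{Z^\xi_H},\qquad Z_H^\xi=\sum_\omega\pi(\omega)\,q^{n_\xi(\omega)}.$$
If $\xi'$ is obtained from $\xi$ by merging two blocks $V,V'$, then $n_{\xi'}=n_\xi+\mathbf 1\{V\leftrightarrow V'\text{ in }H/\xi\}$. Hence
$$Z_H^{\xi'}/Z_H^\xi=1+(q-1)\,\phi^\xi_H(V\leftrightarrow V'). \tag{3}$$

For edge sets $P\subset F$, put $\nu_F(\omega)=n_\xi(\omega)-n_\xi(\omega\setminus F)$ and
$$w^\xi_H(P,F)=\phi^\xi_H\big[\mathbf 1\{P\subset\omega\}\,2^{-\nu_F(\omega)}\big],\qquad Q^\xi_H(F)=Z^\xi_H/Z^\xi_{H-F}.$$

**Lemma 4.** *Fix $P\subset F$, and abbreviate these two quantities to $w$ and $Q$.*

*(a) If $\xi$ is coarsened or $H$ is enlarged, then $Q$ does not decrease and $Qw$ does not increase. In particular, $w$ does not increase.*

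*(b) If $\mathcal E$ is an increasing event depending only on edges outside $F$, then*
$$\phi^\xi_H\big[\mathbf 1\{P\subset\omega\}\,2^{-\nu_F}\,\mathbf 1_{\mathcal E}\big]\le w\,\phi^\xi_H(\mathcal E).$$

*Proof.* Write $\omega=\alpha\cup\beta$, with $\alpha\subset F$ and $\beta\cap F=\emptyset$. Add the edges of $\alpha$ to $\beta$ in a fixed order. Then $\nu_F(\alpha\cup\beta)$ counts the edges whose endpoints are already connected in $H/\xi$ when they are added. So it is nondecreasing in both $\beta$ and $\xi$.

We have
$$\phi^\xi_H(\alpha\cup\beta)=Q^{-1}\,\pi(\alpha)\,q^{\nu_F(\alpha\cup\beta)}\,\phi^\xi_{H-F}(\beta),$$
where $\pi(\alpha)$ is the product weight on $F$. Therefore
$$Q=\phi^\xi_{H-F}\Big[\sum_{\alpha\subset F}\pi(\alpha)\,q^{\nu_F(\alpha\cup\beta)}\Big],\qquad Qw=\phi^\xi_{H-F}\Big[\sum_{P\subset\alpha\subset F}\pi(\alpha)\,(q/2)^{\nu_F(\alpha\cup\beta)}\Big].$$
The first integrand is nondecreasing in $(\beta,\xi)$ because $q\ge1$. The second, which we call $W$, is nonincreasing because $q\le2$. The law of $\beta$ increases stochastically under both operations in (a). This proves (a).

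The left side of (b) equals $Q^{-1}\phi^\xi_{H-F}[W\mathbf 1_{\mathcal E}]$. By FKG this is at most $w\,\phi^\xi_{H-F}(\mathcal E)$, which is at most $w\,\phi^\xi_H(\mathcal E)$. ∎

Fix a vertex $x$ and a vertex set $S$ of $H/\xi$. Consider the following exploration, whose *tip* starts at $x$. While the tip is outside $S$ and has an unexamined incident edge, a fixed *rule* selects one such edge as a function of the history so far. This edge is now examined. It is either *taken*, in which case the tip moves to its other end, or *skipped*.

A **backbone** $\gamma$ is a history that ends with the tip in $S$. Write $F_\gamma$ for its examined edges, $P_\gamma$ for its taken edges, and $v_\gamma\in S$ for its final tip. Set $w^\xi_H(\gamma)=w^\xi_H(P_\gamma,F_\gamma)$. The set of backbones does not depend on $\omega$. It is also unchanged if vertices of $S$ are wired to one another.

**Lemma 5.** *Suppose that every path from $x$ to $y$ in $H/\xi$ meets $S$; this holds in particular if $y\in S$. Then, for every $\omega$,*
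$$\mathbf 1\{x\leftrightarrow y\}=\sum_\gamma\mathbf 1\{P_\gamma\subset\omega\}\,2^{-\nu_{F_\gamma}(\omega)}\,\mathbf 1\{v_\gamma\leftrightarrow y\text{ in }\omega\setminus F_\gamma\}. \tag{4}$$

*Proof.* For an edge set $h$, let $\operatorname{odd}(h)$ be its set of odd-degree vertices in $H/\xi$. The cycle space of $\omega$ has dimension $n_\xi(\omega)$ over $\mathbb F_2$. So the number of $h\subset\omega$ with $\operatorname{odd}(h)=\{x\}\triangle\{y\}$ is $2^{n_\xi(\omega)}\mathbf 1\{x\leftrightarrow y\}$.

Given such an $h$, run the exploration, taking an edge exactly when it belongs to $h$. When the tip is at $v$, the unexamined part of $h$ has odd set $\{v\}\triangle\{y\}$. Until the tip reaches $S$ we have $v\ne y$, so $v$ has an unexamined edge. The exploration therefore produces a backbone.

It produces $\gamma$ exactly when $h\cap F_\gamma=P_\gamma$ and $\operatorname{odd}(h\setminus F_\gamma)=\{v_\gamma\}\triangle\{y\}$. The number of such $h$ is
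$$\mathbf 1\{P_\gamma\subset\omega\}\,2^{n_\xi(\omega\setminus F_\gamma)}\,\mathbf 1\{v_\gamma\leftrightarrow y\text{ in }\omega\setminus F_\gamma\}.$$
Sum over $\gamma$ and divide by $2^{n_\xi(\omega)}$. ∎

Taking expectations in (4) with $y=s\in S$ gives
$$\sum_{\gamma:\,v_\gamma=s}w^\xi_H(\gamma)\le\phi^\xi_H(x\leftrightarrow s),\qquad\text{with equality if }S=\{s\}\text{ in }H/\xi. \tag{5}$$

*Proof of Theorem 3.* Fix any rule. In the setting of (1), backbones from $x$ to $S$ examine only edges of $H_1$. By (4), Lemma 4(b) and Lemma 4(a),
$$\phi^0_H(x\leftrightarrow y)\le\sum_\gamma w^0_H(\gamma)\,\phi^0_H(v_\gamma\leftrightarrow y)\le\sum_\gamma w^0_{H_1}(\gamma)\,\phi^0_H(v_\gamma\leftrightarrow y).$$
Applying (5) in $H_1$ gives (1). Similarly, (5) and Lemma 4(a) give
$$\phi^S_H(x\leftrightarrow S)=\sum_\gamma w^S_H(\gamma)\le\sum_\gamma w^0_H(\gamma)\le\sum_{s\in S}\phi^0_H(x\leftrightarrow s),$$
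which is (2). ∎

## 3. Two consequences of the bulk hypothesis

In Sections 3–5 we assume the hypotheses of Theorem 2. We put $c_1=c_0/2$.

For a finite subgraph $H$ of $\mathbb G$, regard all edges outside $H$ as closed. Let $O^*(z,r)$ be the event that some circuit of $\mathbb G^*[A(z,r)]$ surrounds $z$ and crosses only closed edges. It depends only on the edges in
$$E(z,r)=\{e:e^*\subset A(z,r)\}.$$
Every such edge meets $A(z,r)$, and disjoint annuli have disjoint sets $E(z,r)$.

**Lemma 6.** *Let $H$ be a finite subgraph of $\mathbb G$, and let $r_0\le r\le N$.*

*(a) Let $\Sigma\subset\mathbb R^2$ be connected, with diameter at most $kr$, and let $U$ be its open $3r$-neighbourhood. Suppose $H\supset\mathbb G[U]$. With $\phi^\xi_H$-probability at least $c_0^{(k+2)^2}$, some connected open subgraph of $\mathbb G[U]$ has a vertex in $B(y,3r)$ for every $y\in\Sigma$.*

*(b) Suppose no nontrivial block of $\xi$ meets $A(z,r)$. Under $\phi^\xi_H$, conditionally on all edges outside $E(z,r)$, the event $O^*(z,r)$ has probability at least $c_1$.*

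*Proof.* (a) Tile the plane by closed squares of side $r$. At most $(k+2)^2$ of them meet $\Sigma$, and their union is connected. By (W) and FKG, with the stated probability $O(y,r)$ occurs for all their centres $y$.

The centres of two touching squares are at distance $r$ or $\sqrt2\,r$. The corresponding circuits have overlapping interiors, and neither can lie inside the other. They therefore intersect. The union of all the circuits is the required subgraph.

(b) Write $A=A(z,r)$. The planar dual $\widehat H$ of the plane graph $\mathbb G^*[A]$ has edge set $E(z,r)$. Its vertices are the faces of $\mathbb G^*[A]$. Call the face containing $z$ and the unbounded face *special*.

Every vertex of $\mathbb G$ outside $A$ lies in a special face. So does every endpoint of an edge $e\notin E(z,r)$: follow $e$ and then $e^*$ to a point outside $A$, without meeting $\mathbb G^*[A]$. Hence the conditional law is dominated by the measure on $\widehat H$ with the special faces wired together.

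Without this last wiring, the measure is dual to $\phi^0_{\mathbb G^*[A]}$. The decreasing event $O^*(z,r)$ thus has conditional probability at least $c_0/q\ge c_1$. ∎

## 4. Clusters touch a free boundary

Let $\Omega$ be a Jordan domain of diameter at most $N$ with polygonal boundary $\Gamma$. In this section $\Gamma$ need not be a cycle of $\mathbb G$. Let $\partial$ be the set of vertices in $\Omega$ incident with an edge that is not contained in $\Omega$. These vertices are within distance $1$ of $\Gamma$.

For $z\in\Omega$, put
$$R_z=\tfrac13\operatorname{dist}(z,\Gamma),\qquad H_z=\mathbb G[\Omega\cap B(z,10R_z)].$$
Let $T_z$ be the event that an open path in $H_z$ joins a vertex of $B(z,R_z)$ to $\partial$. Set $R_0=10(r_0+1)$.

**Proposition 7.** *There is $t=t(q,K,c_0,r_0)>0$ such that $\phi^0_{H_z}(T_z)\ge t$ whenever $R_z\ge R_0$.*

Fix $z$ with $R=R_z\ge R_0$, and note that $\operatorname{diam}\Gamma\ge6R$. Let $X$ be the set of vertices in $B(z,R/2)$. For $\rho\in[8R,9R]$, let
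$$H^\rho=\mathbb G[\Omega\cap B(z,\rho)].$$

### 4.1 A wired boundary is reached

Choose $y\in\Gamma$ with $|y-z|=3R$. Under $\phi^0_{\mathbb G[B(z,\rho)]}$, apply Lemma 6(a) to the segment $[z,y]$ at scale $R/6$, and require $O(y,R)$ as well. By FKG, both events occur with probability at least some $c_2=c_2(c_0)>0$.

On these events, $X$ is joined to an open circuit in $A(y,R)$ surrounding $y$. That circuit meets $\Gamma$, because $y\in\Gamma$ and $\operatorname{diam}\Gamma\ge6R$. Follow an open path from $X$ to $\Gamma$, and stop just before its first edge that is not contained in $\Omega$. This is an open path in $H^\rho$ from $X$ to $\partial$.

For $q=1$ this already proves Proposition 7, so **assume $q>1$** for the rest of the section.

The edges of $\mathbb G[B(z,\rho)]$ outside $H^\rho$ can only induce wirings among vertices of $\partial$. Hence, whenever one block of $\xi$ contains $\partial\cap V(H^\rho)$,
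$$\phi^\xi_{H^\rho}(X\leftrightarrow\partial)\ge c_2. \tag{6}$$

We have also shown that $H_z$ contains a path from $X$ to $\partial$. Opening all edges of $H_z$ and using finite energy gives, for every $\lambda>1$,
$$\phi^0_{H_z}(T_z)\ge c(K,r_0,\lambda)>0\qquad\text{if }R_0\le R_z<\lambda R_0. \tag{7}$$

### 4.2 A gain at every scale

Let $\lambda\ge10$ be a constant to be chosen, and suppose $r:=R/\lambda\ge R_0$. Choose a maximal $r/4$-separated subset $\{z_1,\dots,z_m\}$ of
$$\{y\in\Omega:\ \operatorname{dist}(y,\Gamma)=3r,\ |y-z|\le9R\}.$$
Then $m\le m_0:=C\lambda^2$, with $C$ absolute. Also $R_{z_i}=r$, $H_{z_i}\subset H_z$ and $|z_i-z|\ge2.7R$. Let $I_i$ be the set of vertices in $B(z_i,r/2)$.

Fix $\rho\in[8R,9R]$. Write $H=H^\rho$ and
$$S=\Big(\partial\cup\bigcup_iI_i\Big)\cap V(H).$$
We use two kinds of wiring:

- $\xi$ has the two blocks $X$ and $S$;
- $\xi_i$ has the two blocks $X$ and $I_i$, restricted to the graph under consideration.

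All other blocks are singletons. Thus $\xi$ is coarser than $\xi_i$ on $H$.

Consider backbones in $H$ from the wired vertex $X$ to $S$, with the following **clockwise rule**. At $X$, use any fixed order of the edges. At any other tip $v$, the most recently examined edge is incident with $v$. Select the first unexamined edge of $H$ clockwise from it around $v$. If the most recently examined edge is a loop, start from a fixed one of its two ends.

If an edge of $H$ contains a point at distance $3r$ from $\Gamma$, then both its endpoints are within $r/4+1<r/2$ of some $z_i$. They lie in $S$, so the edge is never examined. Consequently:

> All edges examined by a backbone lie at distance greater than $3r$ from $\Gamma$. Every backbone ends in some $I_i$.

**Lemma 8.** *For every $\varepsilon\in(0,1)$ there is $\mu=\mu(\varepsilon,q,c_0)\ge10$ with the following property. Suppose $\lambda\ge\mu$ and $B(z_i,\mu r)\subset B(z,\rho)$. Then every backbone $\gamma$ ending in $I_i$ satisfies*
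$$w_H^\xi(\gamma)\le\varepsilon\,w_H^{\xi_i}(\gamma).$$

*Proof.* Choose positive integers $k$ and $J$ such that
$$2(1-c_1)^k\le\frac{c_0}4,\qquad\theta^J\le\varepsilon,\qquad\text{where }\theta=\frac{1+(q-1)c_0/4}{1+(q-1)c_0/2}<1.$$
Put $s_j=4r\,2^{(2k+1)j}$ and $\mu=2s_J/r$. For $1\le j\le J$, let
$$U_j=\{y:s_{j-1}<|y-z_i|<s_j\},\qquad A_j=A(z_i,2^ks_{j-1}).$$
Thus $U_j$ contains $2k+1$ disjoint dyadic annuli, and $A_j$ is the middle one. Since $\mu r\le R$, the set $X$ lies outside $B(z_i,\mu r)$.

Write $F=F_\gamma$, and let $F^*$ be the union of the edges dual to $F$. Then $F^*$ is disjoint from $\Gamma$.

*Step 1: $F^*$ crosses every $U_j$.* Let $e_0$ be the last taken edge whose starting vertex is outside $B(z_i,\mu r-1)$. Every later tip, except the final one, is a vertex of this disc outside $X\cup S$. All edges of $\mathbb G$ at such a vertex belong to $H$.

Suppose $e,e'$ are examined consecutively, from $e_0$ onwards. By the clockwise rule, all edges lying clockwise between $e$ and $e'$ around the current tip have already been examined. So $e^*$ and $e'^*$ are connected within $F^*$.

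It follows that $F^*$ connects $e_0^*$ to the dual of the last edge of $\gamma$. The former has a point at distance at least $\mu r-2>s_J$ from $z_i$. The latter meets $B(z_i,r)$. This proves Step 1.

*Step 2: splitting the boundary in $A_j$.* The curve $\Gamma$ also crosses $U_j$, since it has points at distance $3r$ and at distance at least $3R$ from $z_i$. Choose simple arcs $\tau\subset F^*$ and $\tau'\subset\Gamma$ that join the two boundary circles of $U_j$ and otherwise lie in $U_j$. They are disjoint. So $U_j\setminus(\tau\cup\tau')$ has two components, one on each side of $\tau$.

These components partition $\partial\cap A_j$ into two sets $V_j,V_j'\subset S$. We claim:

1. No path of $H-F$ contained in $U_j$ joins $V_j$ to $V_j'$.
2. Every circuit of $\mathbb G[A_j]$ surrounding $z_i$ contains a path of $\mathbb G[\Omega\cap A_j]$ from $V_j$ to $V_j'$.

The first claim holds because edges of $H-F$ meet neither $\tau$ nor $\tau'$.

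For the second, the circuit meets $\tau'$ and crosses $\tau$ an odd number of times. Delete its edges that are not contained in $\Omega$; there is at least one. The remaining edges form paths that avoid $\tau'$ and have their endpoints in $\partial\cap A_j$. These paths carry all crossings of $\tau$, because the edges of $F$ are contained in $\Omega$. One of them crosses $\tau$ an odd number of times, and hence joins $V_j$ to $V_j'$. By (W) such circuits exist, so both sets are nonempty.

*Step 3: wiring one scale at a time.* Let $\zeta_0=\xi_i$. Obtain $\zeta_j'$ from $\zeta_{j-1}$ by adding the two blocks $V_j$ and $V_j'$. Obtain $\zeta_j$ from $\zeta_j'$ by merging these two blocks. The wiring $\xi$ is coarser than $\zeta_J$.

In $\zeta_j$, all of $\partial\cap A_j$ is wired together. So on the edges of $\mathbb G[\Omega\cap A_j]$, the measure $\phi_H^{\zeta_j}$ dominates $\phi^0_{\mathbb G[A_j]}$. By claim 2 and (W), an open path joins $V_j$ to $V_j'$ with $\phi^{\zeta_j}_H$-probability at least $c_0$. Undoing the merge gives
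$$\phi_H^{\zeta_j'}(V_j\leftrightarrow V_j')\ge c_0/q\ge c_0/2.$$

Now consider $H-F$. All nontrivial blocks of $\zeta_j'$ other than $V_j,V_j'$ lie outside $U_j$. By claim 1, a connection between $V_j$ and $V_j'$ requires an open path from $A_j$ that leaves $U_j$. Then $O^*$ fails in all $k$ inner dyadic annuli of $U_j$, or in all $k$ outer ones. By Lemma 6(b),
$$\phi_{H-F}^{\zeta_j'}(V_j\leftrightarrow V_j')\le2(1-c_1)^k\le c_0/4.$$

Apply (3) to both $H$ and $H-F$:
$$\frac{Q_H^{\zeta_j}(F)}{Q_H^{\zeta_j'}(F)}=\frac{1+(q-1)\,\phi_H^{\zeta_j'}(V_j\leftrightarrow V_j')}{1+(q-1)\,\phi_{H-F}^{\zeta_j'}(V_j\leftrightarrow V_j')}\ge\theta^{-1}.$$
By Lemma 4(a), the other coarsenings do not decrease $Q$. Hence $Q^\xi_H(F)\ge\theta^{-J}Q^{\xi_i}_H(F)$. The same lemma gives
$$Q^\xi_H(F)\,w^\xi_H(\gamma)\le Q^{\xi_i}_H(F)\,w^{\xi_i}_H(\gamma).$$
Together these yield $w^\xi_H(\gamma)\le\theta^Jw^{\xi_i}_H(\gamma)\le\varepsilon\, w^{\xi_i}_H(\gamma)$. ∎

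### 4.3 A large first moment with free boundary conditions

Write $\phi=\phi^0_{H_z}$. Let $Y_i$ be the event that an open circuit in $A(z_i,r)$ surrounding $z_i$ is joined in $H_z$ to a vertex of $B(z,R)$.

**Lemma 9.** *If $\varepsilon\in(0,1)$ and $\lambda\ge2\mu/\varepsilon$, with $\mu$ from Lemma 8, then*
$$\sum_i\phi(Y_i)\ge \frac{c_0^2c_2}{2\varepsilon}.$$

*Proof.* Let $u_i=\phi^{\xi_i}_{H_z}(X\leftrightarrow I_i)$, which does not depend on $\rho$. By (5) and monotonicity,
$$\sum_{\gamma:\,v_\gamma\in I_i}w^{\xi_i}_{H^\rho}(\gamma)\le u_i.$$
Combining (6), the equality case of (5), Lemma 4(a) and Lemma 8, we get
$$c_2\le\phi^\xi_{H^\rho}(X\leftrightarrow S)=\sum_\gamma w^\xi_{H^\rho}(\gamma)\le\sum_ig_i(\rho)\,u_i,$$
where
$$g_i(\rho)=\begin{cases}\varepsilon&\text{if }|z_i-z|\le\rho-\mu r,\\ 1&\text{if }\rho-\mu r<|z_i-z|<\rho+\mu r,\\ 0&\text{if }|z_i-z|\ge\rho+\mu r.\end{cases}$$
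In the last case $I_i$ does not meet $H^\rho$.

The average of $g_i(\rho)$ over $\rho\in[8R,9R]$ is at most $\varepsilon+2\mu/\lambda\le2\varepsilon$. Hence $\sum_iu_i\ge c_2/(2\varepsilon)$.

It remains to show that $\phi(Y_i)\ge c_0^2u_i$. The discs $B(z,R)$ and $B(z_i,2r)$ are disjoint and lie in $\Omega\cap B(z,10R)$. So $O(z,R/2)\cap O(z_i,r)$ has $\phi$-probability at least $c_0^2$.

On this event, condition on the innermost open circuit in each of the two annuli, and on all edges on or inside these circuits. The remaining edges have the random-cluster law with each circuit wired. This law dominates the restriction of $\phi^{\xi_i}_{H_z}$ to the same edges, because $X$ and $I_i$ lie inside the respective circuits.

Any path from $X$ to $I_i$ contains a path of remaining edges between the two circuits. So the circuits are joined with conditional probability at least $u_i$, and in that case $Y_i$ occurs. ∎

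### 4.4 Proof of Proposition 7

There is an absolute constant $C_1$ such that every $r/4$-separated set splits into at most $C_1$ subsets that are $40r$-separated. Fix $\varepsilon\in(0,1)$ with $c_0^2c_2/(2\varepsilon)\ge2C_1$, and fix $\lambda=2\mu/\varepsilon$. Let $t$ be the smaller of $c_1/m_0^2$ and the constant in (7).

We prove by induction on $n$ that $\phi^0_{H_z}(T_z)\ge t$ whenever $\lambda^nR_0\le R_z<\lambda^{n+1}R_0$. The case $n=0$ is (7).

Let $n\ge1$, and write $T_i=T_{z_i}$. By the induction hypothesis and monotonicity, $\phi(T_i)\ge t$. By Lemma 9, there is a set $\mathcal I$ of indices whose points $z_i$ are $40r$-separated and which satisfies
$$\sum_{i\in\mathcal I}\phi(Y_i)\ge2.$$
Moreover $T_i\cap Y_i\subset T_z$, since a path from $B(z_i,r)$ to $\partial$ meets every circuit in $A(z_i,r)$ surrounding $z_i$.

We claim that for distinct $i,j\in\mathcal I$,
$$c_1\,\phi(T_i\cap T_j)\le\phi\big(T_i\cap T_j\cap O^*(z_i,10r)\big)\le\phi(T_i)\,\phi(T_j). \tag{8}$$
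The first inequality follows from Lemma 6(b), because $T_i\cap T_j$ does not depend on $E(z_i,10r)$.

For the second, reveal the open clusters of the vertices in $B(z_j,10r)$, together with all edges touching them. This determines $T_j$. On $O^*(z_i,10r)$, these clusters avoid $B(z_i,10r)$. Whenever they avoid that disc, $T_i$ depends only on unrevealed edges. Those edges have the free law on a subgraph of $H_z$, so $T_i$ has conditional probability at most $\phi(T_i)$. This proves (8).

Retain each $i\in\mathcal I$ with probability $t/\phi(T_i)$, independently of everything else. Let $\mathcal E_i$ be the event that $i$ is retained and $T_i\cap Y_i$ occurs. By FKG and (8),
$$\mathbb P(\mathcal E_i)\ge t\,\phi(Y_i),\qquad\mathbb P(\mathcal E_i\cap\mathcal E_j)\le t^2/c_1\quad(i\ne j).$$
Bonferroni's inequality now gives
$$\phi(T_z)\ge\mathbb P\Big(\bigcup_{i\in\mathcal I}\mathcal E_i\Big)\ge2t-\frac{m_0^2t^2}{c_1}\ge t.$$
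This completes the induction. ∎

## 5. Proof of Theorem 2

We first find points from which the nearby boundary belongs to a prescribed arc. Below, a curve "in $\Omega$" may have its endpoints on $\Gamma$.

**Lemma 10.** *For every $L$ there are $M\ge4$ and $\delta\in(0,1/2)$ with the following property. In any quad with $\ell\le L$, there is a point $z_0\in\Omega$ such that, writing $\sigma=\operatorname{dist}(z_0,\Gamma)$, each arc $\Gamma'\in\{(ab),(cd)\}$ satisfies:*

*(i) A curve in $\Omega\cap B(z_0,M\sigma)$ joins $z_0$ to the interior of $\Gamma'$.*

*(ii) Some $z\in\Omega$ with $\operatorname{dist}(z,\Gamma)=\delta\sigma$ is joined to $z_0$ by a curve in $B(z_0,M\sigma)$ that stays at distance at least $\delta\sigma$ from $\Gamma$. Moreover, every curve from this $z$ to $\Gamma$ in $\Omega\cap B(z,M\delta\sigma)$ ends in the interior of $\Gamma'$.*

*Proof.* We use Beurling's estimate [Law, §3.8]. If a connected set crosses an annulus with radii $s<s'$, then Brownian motion crosses the annulus without hitting that set with probability at most $C(s/s')^{1/2}$. We apply it to the complement of $\Omega$, which is connected and unbounded.

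Map the quad conformally onto a rectangle, and let $z_0$ correspond to its centre. Seen from $z_0$, both $(ab)$ and $(cd)$ have harmonic measure at least $3\alpha$, for some $\alpha=\alpha(L)>0$. Split $\Gamma'$ into consecutive arcs $\Gamma_1,\Gamma_2,\Gamma_3$, each of harmonic measure at least $\alpha$. Choose $M\ge4$ with $CM^{-1/2}\le\alpha/3$. Then choose $\delta<1/(2M)$ with $C(2M\delta)^{1/2}<\alpha$.

Run Brownian motion from $z_0$ until it hits $\Gamma$. Let $z$ be its first point at distance $\delta\sigma$ from $\Gamma$. With probability at least $\alpha/3$, the trajectory ends in $\Gamma_2$, stays in $B(z_0,M\sigma)$, and stays in $B(z,M\delta\sigma)$ after reaching $z$. Fix such a trajectory, and call its endpoint $y$. This gives (i) and the first part of (ii).

Suppose the second part of (ii) fails. Then a curve in $\Omega\cap B(y,2M\delta\sigma)$ joins $y\in\Gamma_2$ to a point of $\Gamma$ outside the interior of $\Gamma'$. This curve separates $z_0$ from the interior of $\Gamma_1$ or from that of $\Gamma_3$. So Brownian motion from $z_0$ hits $B(y,2M\delta\sigma)$ before leaving $\Omega$ with probability at least $\alpha$. Since $|z_0-y|\ge\sigma$, this contradicts Beurling's estimate. ∎

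Take a quad with $\ell\le L$ and diameter at most $N$. Let $z,z'$ be the points given by Lemma 10 for its two arcs, and put $R=\delta\sigma/3$. The hypotheses of Theorem 2 are symmetric under duality, so Sections 3 and 4 apply to both $\mathbb G$ and $\mathbb G^*$.

**Claim.** *Let $\mathbb G'$ be $\mathbb G$ or $\mathbb G^*$, and suppose $R\ge R_0$. The following event has $\phi^0_{\mathbb G'[\Omega]}$-probability at least some $c=c(L,q,K,c_0,r_0)>0$. There is an open path in $\mathbb G'[\Omega]$ whose two endpoints are incident with edges of $\mathbb G'$ that first meet $\Gamma$ in the interiors of $(ab)$ and $(cd)$, respectively.*

*Proof.* Let $\Sigma$ be the union of the curves from $z_0$ to $z$ and to $z'$. It has diameter at most $6MR/\delta$ and stays at distance at least $3R$ from $\Gamma$. Intersect the event of Lemma 6(a) for $\Sigma$ at scale $R/3$ with
$$O(z,R),\qquad O(z',R),\qquad T_z,\qquad T_{z'}.$$
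By Proposition 7, monotonicity and FKG, this intersection has probability at least some $c>0$ depending only on the stated parameters.

The connected subgraph from Lemma 6(a) has vertices in $B(z,R)$, $B(z',R)$ and $B(z_0,R)$. Since $z$ and $z'$ are at distance at least $3R$ from $z_0$, it meets both circuits. The paths realizing $T_z$ and $T_{z'}$ meet the respective circuits too.

Extend the path realizing $T_z$ along one more edge, until it first meets $\Gamma$. It stays in $B(z,10R+1)\subset B(z,M\delta\sigma)$, and its starting point is joined to $z$ by a segment in $\Omega$. By Lemma 10(ii), it meets $\Gamma$ in the interior of $(ab)$. The same argument applies to $z'$ and $(cd)$. ∎

**Lower bound in (S).** Suppose first that $R\ge R_0$. Apply the Claim to $\mathbb G$, noting that $\phi^\xi_D$ dominates $\phi^0_{\mathbb G[\Omega]}$ on the edges of $\mathbb G[\Omega]$. The two additional edges belong to $D$ and end at vertices of $(ab)$ and $(cd)$. Given the configuration in $\mathbb G[\Omega]$, both are open with probability at least $(2K)^{-2}$. Hence $\phi^\xi_D(\mathcal C)\ge c(2K)^{-2}$.

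If $R<R_0$, Lemma 10(i) gives a curve in $\Omega$ from $(ab)$ to $(cd)$ of diameter at most $6MR_0/\delta$. Consider the faces in $\Omega$ whose closures meet this curve. Their boundaries form a connected subgraph of $D$ that meets both arcs and has a bounded number of edges. Finite energy gives the lower bound.

**Upper bound in (S).** If $\ell\ge1/L$, the extremal distance between $(bc)$ and $(da)$ is at most $L$. Apply Lemma 10 to these two arcs. By monotonicity, we may assume that all of $\Gamma$ is wired. The edges of $\Gamma$ are then independent of one another and of the remaining edges. The dual of the remaining configuration has law $\phi^0_{\mathbb G^*[\Omega]}$.

If $R\ge R_0$, apply the Claim to $\mathbb G^*$ and the arcs $(bc),(da)$. The two additional dual edges cross an edge of $(bc)$ and an edge of $(da)$. Both of these are closed with probability at least $K^{-2}$. In that case a curve joins $(bc)$ to $(da)$ without meeting any open edge, so $\mathcal C$ fails.

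If $R<R_0$, a curve of bounded diameter joins the interiors of $(bc)$ and $(da)$ in $\Omega$. Closing the boundedly many edges of $D$ that meet it prevents $\mathcal C$. Finite energy completes the proof. ∎

## 6. Proof of Theorem 1

Let $\mathbb G$ be a symmetric lattice. Constants in this section may depend on $\mathbb G$ and $q$. As in [DT], identify a rectangle $\mathcal R$ with the graph of edges having an endpoint in it, and let $\mathcal H_{\mathcal R}$ be its horizontal crossing event. Put $\Lambda_n=[-n,n]^2$. Let $\partial\Lambda_n$ be the set of its vertices incident with an edge outside $\Lambda_n$. The superscript $1$ denotes wired boundary conditions.

We use the following result.

**Dichotomy** ([DT, Theorem 2 and Corollaries 3 and 4]). *For a symmetric lattice, $q\ge1$ and $p=p_c$, one of the following holds.*

- **(Cont)** *For every $\rho>0$ there is $c_\rho>0$ such that, for all $n\ge1$ and all boundary conditions $\xi$,*
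$$c_\rho\le\phi^\xi_{[-n,(\rho+1)n]\times[-n,2n]}\big(\mathcal H_{[0,\rho n]\times[0,n]}\big)\le1-c_\rho.$$
- **(Disc)** *There is $c>0$ such that, for all $n\ge1$,*
$$\phi^0_{\Lambda_{2n}}(\mathcal H_{\Lambda_n})\le e^{-cn},\qquad\phi^1_{\Lambda_{2n}}(\mathcal H_{\Lambda_n})\ge1-e^{-cn}.$$

**Excluding (Disc).** Suppose (Disc) holds. For large $m$, let
$$a_m=\max_{s\in\partial\Lambda_m}\phi^0_{\Lambda_m}(0\leftrightarrow s).$$
By rotation invariance, the maximum is attained at a vertex $s$ with first coordinate $m+O(1)$. Let $u=(u_1,u_2)$ be a point of $\mathbb Z^2$ nearest to $s$. By periodicity, $u$ is a vertex, and it is joined to $s$ by a path of bounded length. FKG and finite energy give
$$\phi^0_{\Lambda_{2m}}(0\leftrightarrow u)\ge c'a_m.$$
By reflection, the same bound holds for $\bar u=(u_1,-u_2)$.

Concatenate $24$ translates of these connections, with displacements alternating between $u$ and $\bar u$, from $(-12u_1,0)$ to $(12u_1,0)$. All the translated boxes lie in $[-15m,15m]\times[-4m,4m]$. The resulting path crosses $\Lambda_{10m}$ horizontally. By FKG and monotonicity,
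$$(c'a_m)^{24}\le\phi^0_{\Lambda_{20m}}(\mathcal H_{\Lambda_{10m}})\le e^{-10cm}.$$
Thus $a_m$ decays exponentially. Inequality (2) now gives
$$\phi^1_{\Lambda_m}(0\leftrightarrow\partial\Lambda_m)\le Cm\,a_m.$$

A horizontal crossing of $\Lambda_{2m}$ visits one of $O(m)$ vertices near the vertical axis, and joins it to distance $2m-O(1)$. At a constant cost in probability, that vertex can also be joined to a nearest point $v\in\mathbb Z^2$. Then $v$ is joined to $v+\partial\Lambda_m$. A union bound, monotonicity and translation invariance give
$$\phi^1_{\Lambda_{4m}}(\mathcal H_{\Lambda_{2m}})\le C'm\,\phi^1_{\Lambda_m}(0\leftrightarrow\partial\Lambda_m)\le C''m^2a_m\longrightarrow0.$$
This contradicts (Disc). Hence (Cont) holds.

**Conclusion.** Use (Cont) with $\rho=4$ and $\rho=1/4$, together with translations and rotations. It gives lower bounds for primal and dual long-way crossings of rectangles of aspect ratio $4$, uniformly in the configuration outside the enlarged rectangles.

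For large $r$, place a bounded number of such rectangles, with short side $\lfloor r/100\rfloor$, along the middle circle of $A(z,r)$, so that consecutive rectangles cross each other. Their enlargements lie inside the annulus. The usual FKG gluing gives (W) for all sufficiently large $r$, with $N=\infty$.

After rescaling, $\mathbb G$ has bounded geometry, since it is periodic and $0<p_c<1$. Rescaling preserves extremal distances, so Theorem 2 gives (S). Finally, Lemma 6(b), applied in disjoint dyadic annuli, shows that the wired infinite-volume measure has no infinite cluster. ∎
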